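\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Pre}{Pre}
\newcommand{\Z}{\mathbb Z}

\title{Counterexamples to Sch\"utzenberger's factorization\\
and commutative equivalence conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an explicit finite maximal code over two letters that is not
commutatively equivalent to any prefix code. This disproves both the
factorization conjecture and the commutative equivalence conjecture for finite
maximal codes. We then settle the problem of information theory behind these
conjectures. For every finite alphabet and all positive letter costs that are
not all equal, there is a finite source for which some uniquely decipherable
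code has strictly smaller expected cost than every prefix code. The proofs are
elementary and can be checked by hand.
\end{abstract}

\section{Introduction}

Let $A$ be a finite alphabet with at least two letters. A \emph{code} is a set
$C\subseteq A^+$ such that every word has at most one factorization into words
of $C$. It is \emph{maximal} if it is not properly contained in another code
over $A$, and \emph{prefix} if none of its words is a proper prefix of another.
We identify a finite set of words with the sum of its elements in the ring
$\Z\langle A\rangle$ of noncommutative polynomials. The empty word is $1$.
The \emph{content} of a word is the vector of the numbers of occurrences of its
letters. Two codes are \emph{commutatively equivalent} if there is a
content-preserving bijection between them.

Two of the main problems on finite codes go back to Sch\"utzenberger
\cite{Sch,PS}; see \cite[Chapter~14]{BPR} and \cite{DF13,DF22}.

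\medskip\noindent
\textbf{Factorization conjecture.}
\emph{For every finite maximal code $C$ there are finite sets
$P,S\subseteq A^*$ such that $C-1=P(A-1)S$.}

\medskip\noindent
\textbf{Commutative equivalence conjecture.}
\emph{Every finite maximal code is commutatively equivalent to a prefix code.}

\medskip
The first conjecture implies the second. Both are motivated by a question of
information theory \cite{Karp,CG,PS}. By the Kraft--McMillan theorem, any code
can be replaced by a prefix code with the same word lengths. Do prefix codes
still suffice for optimal coding when the letters have different costs?

\subsection*{Previous results}

The strongest general result is due to Reutenauer \cite{Reu}. Extending a
commutative theorem of Sch\"utzenberger \cite{Sch}, he proved that every finite
maximal code satisfies $C-1=P(A-1)S$ for some $P,S\in\Z\langle A\rangle$.
The question was whether negative coefficients can always be avoided.

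Over $\{a,b\}$ this was proved for codes whose words contain at most $m$
occurrences of $b$ in the following cases: $m=1$ (Restivo \cite{Res}), $m=2$
(De Felice and Reutenauer \cite{DFR}), $m=3$ (De Felice \cite{DF93}), $b^m\in C$
with $m$ prime or $m=4$ (Zhang and Gu \cite{ZG}), and $m=4$ with $a^p\in C$ for
a prime $p$ (De Felice \cite{DF13}).

In the negative direction, Shor \cite{Shor} found a finite code that is not
commutatively equivalent to a prefix code, and Cordero \cite{Cor19} found
others. These codes are not maximal, and none of them is known to lie in a
finite maximal code. Recent work has mostly addressed the weaker triangle
conjecture \cite{ZS,DF22,Cor23}. A weak form of commutative equivalence is
proved in \cite{Kra}, where the commutative equivalence conjecture is recorded
as open.

\subsection*{New results}

Both conjectures are false.

\begin{maintheorem}\label{thm:A}
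Let $A=a+b$. Define the words
\[
 s=babb,\qquad h=baaa,\qquad w=babaa\,s\,b^5
\]
and the polynomials
\begin{align*}
 B&=1+a+b+ab, & R&=1+ba+bab+baba+babab,\\
 F&=aa+s+b^5A^2B+hssaa, & S&=B+sF,\\
 \Pi&=\textstyle\sum_{i=0}^{6}b^i+a+ba+baa+bab+b^5a, &&\\
 Q_a&=\Pi+h(1+b+ba+bab), & P_a&=R+(1+ba)sQ_a,\\
 Q_b&=\Pi+hssP_a, & P_b&=R+(1+ba)sQ_b,
\end{align*}
\[
 P=P_a+w\bigl(a(P_a-1)+b(P_b-1)-1\bigr).
\]
Then $C=1+P(A-1)S$ is a finite maximal code with $4003$ words, among them $aa$
and $bb$. It is not commutatively equivalent to a prefix code. It has no
factorization $C-1=P'(A-1)S'$ in which $P'$ and $S'$ are polynomials with
nonnegative coefficients.
\end{maintheorem}

Now let $c:A\to(0,\infty)$ assign a cost to each letter, and extend $c$
additively to words. A \emph{finite source} is a probability distribution on a
finite set. An \emph{encoding} of the source is a bijection from that set onto
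a code over $A$.

\begin{maintheorem}\label{thm:B}
For every finite alphabet $A$ with $|A|\ge2$ and every $c:A\to(0,\infty)$, the
following are equivalent.
\begin{enumerate}
\item[\rm(i)] All letters have the same cost.
\item[\rm(ii)] Every finite maximal code over $A$ has the same multiset of word
costs as some prefix code over $A$.
\item[\rm(iii)] For every finite source, the minimum expected cost over all
encodings is attained by a prefix code.
\end{enumerate}
\end{maintheorem}

That (i) implies (ii) and (iii) is the classical theory of Kraft, McMillan and
Huffman. The converses are new. They show that prefix codes can be suboptimal
on every channel with unequal letter costs, for instance on the binary channel
with costs $1$ and $2$. They also show that both conjectures fail over every
alphabet with at least two letters.

Section~\ref{sec:prelim} proves two known criteria, and
Section~\ref{sec:construction} contains the construction.
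Theorems~\ref{thm:A} and~\ref{thm:B} are deduced from it, independently of each
other, in Sections~\ref{sec:A} and~\ref{sec:B}.

\section{Two criteria}\label{sec:prelim}

Inequalities between polynomials are coefficientwise. The \emph{words of} a
polynomial $U$ are the elements of its support $\supp U$. For $U\ge0$ we write
$|U|$ for the sum of the coefficients.

A positive probability distribution $\pi$ on $A$ extends multiplicatively to
words, and then additively to sets and polynomials. We use McMillan's
inequality: $\pi(Y)\le1$ for every code $Y$ \cite[Section~2.4]{BPR}.

The first criterion is due to Reutenauer \cite{Reu}; see also
\cite[Theorem~2.1]{DF13}. We include a proof for completeness.

\begin{lemma}\label{lem:code}
Let $P,S\in\Z\langle A\rangle$ have constant term $1$. If
$C=1+P(A-1)S\ge0$, then $C$ has coefficients $0,1$ and is a finite maximal
code.
\end{lemma}

\begin{proof}
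The constant term of $C$ is $0$. Inverting $1-C=P(1-A)S$ in the ring of formal
series gives
\[
 \sum_{k\ge0}A^k=S\Bigl(\sum_{k\ge0}C^k\Bigr)P .
\]
Put $Y=\supp C$. Then every word belongs to the set $(\supp S)\,Y^*(\supp P)$.
For the uniform distribution $\pi$ we have $\pi(A^*)=\infty$, and hence
$\pi(Y^*)=\infty$. Also $\pi(C)=1$.

Suppose that some power $C^k$ has a coefficient at least $2$. Then
$Z=\supp C^k$ satisfies $\pi(Z)<1$. Since $Y^*=\bigcup_{j<k}Y^jZ^*$ as sets, we
get $\pi(Y^*)\le k/(1-\pi(Z))$, a contradiction. So $C=Y$, and no word has two
factorizations over $Y$ with the same number of factors.

If $Y$ were not a code, there would be a relation
$y_1\cdots y_i=y'_1\cdots y'_j$ over $Y$ with $y_1\ne y'_1$. Then
$y_1\cdots y_iy'_1\cdots y'_j=y'_1\cdots y'_jy_1\cdots y_i$ would be two
factorizations with $i+j$ factors. So $Y$ is a code. It is maximal because
$\pi(Y)=1$.
\end{proof}

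In the next lemma, the \emph{weight} of a word is either its content or its
cost for some fixed positive letter costs. For a polynomial or series $U$, let
$[U]_\lambda$ be the sum of the coefficients of the words of weight $\lambda$.
The lemma is a form of the classical inequalities for prefix codes
\cite{Karp,CG,PS}.

\begin{lemma}\label{lem:obstruction}
Let $C=1+P(A-1)S$ be a code, with $P,S\in\Z\langle A\rangle$, and suppose that
$[PS]_\lambda<0$ for some $\lambda$. Then no prefix code has the same multiset
of weights as $C$. Moreover, there are no polynomials $P',S'\ge0$ with
$C-1=P'(A-1)S'$.
\end{lemma}

\begin{proof}
The map $U\mapsto\sum_\lambda[U]_\lambda z^\lambda$ is a ring homomorphism into
a commutative ring of formal series. So $(1-C)A^*=P(1-A)SA^*$ has the same image
as $PS$, and this image has a negative coefficient. For any other factorization
$C-1=P'(A-1)S'$ it is also the image of $P'S'$, which excludes $P',S'\ge0$.

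If a prefix code $Y$ had the same weights as $C$, then $(1-Y)A^*$ would have the
same image too. But $(1-Y)A^*$ is the sum of the words with no prefix in $Y$, so
it is nonnegative.
\end{proof}

It therefore suffices to find $P$ and $S$ such that $1+P(A-1)S\ge0$ while some
$[PS]_\lambda$ is negative.

\section{The construction}\label{sec:construction}

In this section $A$ is any finite alphabet containing two distinct letters
$a,b$. Put
\[
 s=babb,\qquad x=babaa,\qquad B=1+A+ab,\qquad R=1+ba+bab+baba+babab .
\]
Fix an arbitrary polynomial $F\ge0$, and set
\[
 S=B+sF .
\]
For $P,Q\in\Z\langle A\rangle$ define
\[
 \Gamma(P)=1+P(A-1)S,\qquad T(Q)=S+Q(A-1)S .
\]
For every word $v$, the definitions give
\begin{align}
 \Gamma(P+vQ)&=\Gamma(P)-vS+v\,T(Q),\label{eq:sub1}\\
 T(Q+vP)&=T(Q)-v+v\,\Gamma(P).\label{eq:sub2}
\end{align}
Replacements of this kind are familiar from constructions of factorizing codes;
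compare the substitution operation of \cite{DF06}.

For a finite nonempty set $V$ of words, let $\Pre(V)$ be the set of all proper
prefixes of words of $V$. If $V$ is a prefix code, then $1+\Pre(V)(A-1)$ is the
set of leaves of the complete tree whose internal nodes are $\Pre(V)$. This set
contains $V$. Hence
\begin{equation}\label{eq:tree}
 T(\Pre(V))\ge VS\qquad\text{for every finite nonempty prefix code }V.
\end{equation}

Call a polynomial $Q$ \emph{admissible} if $Q\ge0$ and $T(Q)\ge F$. Admissible
polynomials produce codes that contain $AsF$.

\begin{lemma}\label{lem:base}
If $Q$ and $Q'$ are admissible, then
\[
 \Gamma(R+sQ+ba\,sQ')\ \ge\ aa+bb+AsF+xS .
\]
\end{lemma}

\begin{proof}
Expanding the product gives
\begin{equation}\label{eq:R}
 R(A-1)=(E-1-ba)+X+(1+ba)s,
\end{equation}
where
\[
 E=A+ba(A-b)\ge A,\qquad X=bab(A-a-b)+baba(A-b)+babab(A-b)\ge x .
\]
Put $K=1+(E-1-ba)B$. From $(A-1)B=A^2-1+(A-1)ab$ we obtain
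\[
 K=(A^2-ab-ba)+(A-b)ab+ba\bigl((A-b)A-ab\bigr)+ba(A-b)ab .
\]
Each of the four terms is nonnegative, and $K\ge aa+bb$. For two letters,
\[
 E=a+b+baa,\qquad X=babaa+bababa,\qquad K=aa+bb+aab+baaa+baaab .
\]
Multiplying \eqref{eq:R} on the right by $S=B+sF$ gives
\[
 \Gamma(R)=K+EsF+XS+(1+ba)s(S-F).
\]
By \eqref{eq:sub1},
\[
 \Gamma(R+sQ+ba\,sQ')
 =K+EsF+XS+s\bigl(T(Q)-F\bigr)+ba\,s\bigl(T(Q')-F\bigr).
\]
The last two terms are nonnegative because $Q$ and $Q'$ are admissible.
\end{proof}

The next identity is the source of the negative coefficient. It uses the fact
that $S$ contains every letter.

\begin{lemma}[Exchange]\label{lem:exchange}
For each $y\in A$, let $P_y$ be a polynomial with $\Gamma(P_y)\ge AsF$. Put
\[
 D=\sum_{y\in A}y(P_y-1)\;-\;1 .
\]
Then
\begin{equation}\label{eq:exchange}
 A^2B+D(A-1)S=(S-A)+\sum_{y\in A}y\bigl(\Gamma(P_y)-AsF\bigr)\ \ge\ 0 .
\end{equation}
Consequently, for every polynomial $P^\circ$ and every word $w$,
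\begin{equation}\label{eq:exchange2}
 \Gamma(P^\circ+wD)\ \ge\ \Gamma(P^\circ)-wA^2B .
\end{equation}
\end{lemma}

\begin{proof}
Since $D=\sum_y yP_y-(A+1)$,
\begin{align*}
 D(A-1)S&=\sum_y y\bigl(\Gamma(P_y)-1\bigr)-(A^2-1)S\\
 &=\sum_y y\,\Gamma(P_y)-A+S-A^2B-A^2sF .
\end{align*}
This is the identity in \eqref{eq:exchange}. Its right side is nonnegative
because $S\ge B\ge A$. Finally,
$\Gamma(P^\circ+wD)=\Gamma(P^\circ)+wD(A-1)S$, which gives
\eqref{eq:exchange2}.
\end{proof}

Both applications follow the same plan. We include a left translate of $A^2B$
in $F$, so that the exchange can be performed inside a code given by
Lemma~\ref{lem:base}. We also include a long word $f$ in $F$. The term $-1$ of
$D$ then contributes $-wsf$ to $PS$, and we must prevent this term from being
cancelled by words of the same weight. This is possible because $P_y$ can be
chosen separately for each letter $y$. We arrange that $f$ contains two
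overlapping words of $S$. They give two ways of obtaining $f$ in $T(Q)$, and
where one way causes a cancellation we use the other.

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

We use the notation of the theorem, which agrees with that of
Section~\ref{sec:construction}. Put
\[
 f=hssaa,\qquad V=\{aa,s\}\cup b^5A^2,\qquad D=a(P_a-1)+b(P_b-1)-1 .
\]
Thus $P=P_a+wD$ and $w=xsb^5$. Since $S\ge B\ge1$, we have $VS\ge F-f$. Both
$saa$ and $ss$ are words of $S$.

\subsection*{The polynomial $C$ is a finite maximal code}

The sets $V\cup\{h\}$ and $V\cup\{hs\}$ are prefix codes, and
\[
 \Pi=\Pre(V\cup\{h\}),\qquad Q_a=\Pre(V\cup\{hs\}).
\]
By \eqref{eq:tree},
\[
 T(Q_a)\ge VS+hsS\ge(F-f)+hs\cdot saa=F .
\]
So $Q_a$ is admissible, and Lemma~\ref{lem:base} gives
\begin{equation}\label{eq:Pa}
 \Gamma(P_a)\ge aa+bb+AsF+xS .
\end{equation}
Next, $T(\Pi)\ge VS+hS\ge(F-f)+h\cdot ss$. By \eqref{eq:sub2} and
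\eqref{eq:Pa},
\[
 T(Q_b)=T(\Pi)-hss+hss\,\Gamma(P_a)\ge(F-f)+hss\cdot aa=F .
\]
So $Q_b$ is admissible, and $\Gamma(P_b)\ge AsF$ by Lemma~\ref{lem:base}.

Finally, $xS\ge xsb^5A^2B=wA^2B$. Lemma~\ref{lem:exchange} and \eqref{eq:Pa}
now give
\[
 C=\Gamma(P_a+wD)\ge\Gamma(P_a)-wA^2B\ge aa+bb .
\]
By Lemma~\ref{lem:code}, $C$ is a finite maximal code.

At $a=b=1$ the polynomials $S,\Pi,Q_a,P_a,Q_b,P_b,D,P$ take the values $23$,
$12$, $16$, $37$, $49$, $103$, $137$, $174$, respectively. Hence
$|C|=1+174\cdot23=4003$.

\subsection*{A negative coefficient}

Write $(i,j)$ for the content of a word with $i$ letters $a$ and $j$ letters
$b$. We show that
\begin{equation}\label{eq:minus}
 [PS]_{(12,20)}=-1 .
\end{equation}
The words of $S$ have the following contents.
\[
\begin{array}{c|l}
 \text{part of }S&\text{contents}\\\hline
 B&(0,0),\ (1,0),\ (0,1),\ (1,1)\\
 saa&(3,3)\\
 ss&(2,6)\\
 sb^5A^2B&\text{pairs $(i,j)$ with $i\le4$ and $j\ge8$}\\
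 sf&(8,10)
\end{array}
\]

\emph{Step 1.} We claim that
\begin{equation}\label{eq:zeros}
 [Q_aS]_{(6,7)}=[Q_aS]_{(5,6)}=0,\qquad [Q_bS]_{(7,6)}=[Q_bS]_{(6,5)}=0 .
\end{equation}
All four contents have $i\ge5$ and $5\le j\le7$. So only the part $B+saa+ss$ of
$S$ can contribute.

Every word of $\Pi$ other than $baa$ contains at most one $a$. Hence the only
word of $\Pi(B+saa+ss)$ with $i\ge5$ is $baa\cdot saa$, of content $(5,4)$.
Thus $\Pi$ contributes nothing.

The words of $Q_a-\Pi$ have contents $(3,1),(3,2),(4,2),(4,3)$. Their products
with $B$ have $j\le4$. Their products with $saa$ have contents
$(6,4),(6,5),(7,5),(7,6)$. Their products with $ss$ have contents
$(5,7),(5,8),(6,8),(6,9)$. Neither $(6,7)$ nor $(5,6)$ occurs.

Every word of $Q_b-\Pi$ begins with $hss$, so it has $j\ge7$. It cannot
contribute to $(7,6)$ or $(6,5)$. This proves \eqref{eq:zeros}.

\smallskip
\emph{Step 2.} By the definition of $D$,
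\[
 [DS]_{(8,10)}=-[S]_{(8,10)}+[(P_a-1)S]_{(7,10)}+[(P_b-1)S]_{(8,9)} .
\]
Here $P_y-1=(R-1)+sQ_y+ba\,sQ_y$. The polynomial $(R-1)S$ has no word of
content $(7,10)$ or $(8,9)$. Indeed, $sf$ is too long to contribute, and the
product of a word of $R$ with any other word of $S$ has $i\le2+4$.
The words $s$ and $ba\,s$ have contents $(1,3)$ and $(2,4)$, so the remaining
contributions are exactly the four numbers in \eqref{eq:zeros}. Therefore
$[DS]_{(8,10)}=-1$. Since $w$ has content $(4,10)$,
\[
 [wDS]_{(12,20)}=-1 .
\]

\emph{Step 3.} Every word of $P_a$ has $i\le6$. So a word of $P_aS$ of content
$(12,20)$ would be the product of a word of $P_a$ of content $(4,10)$ with
$sf$. The only word of $P_a$ with $j\ge10$ is $ba\,s\,b^6$, of content
$(2,10)$. Hence $[P_aS]_{(12,20)}=0$.

\smallskip
This proves \eqref{eq:minus}, and Theorem~\ref{thm:A} follows from
Lemma~\ref{lem:obstruction}. \qed

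\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

Assume that the letter costs are not all equal. We must show that (ii) and
(iii) fail. Choose a letter $b$ of largest cost $\beta$ and a letter $a$ of cost
$\alpha<\beta$. Define $s,x,B,R$ as in Section~\ref{sec:construction}. From now
on $[U]_\lambda$ refers to cost.

Words of different contents may have the same cost, so we no longer try to
exclude every cancellation. Instead we create $n$ negative terms of the same
cost and show that only $O(1)$ of them are cancelled. Implied constants depend
only on $A$ and $c$. We will use the following bound, which holds because the
prefixes of a single word $v$ have distinct costs:
\begin{equation}\label{eq:path}
 [\Pre(v)\,U]_\lambda\le|U|\qquad\text{for all }U\ge0\text{ and all }\lambda .
\end{equation}

\subsection*{The choice of $F$}

Fix $m\ge4$ so large that the word $u=sa^m$ satisfies
\begin{equation}\label{eq:u}
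 c(u)\ge c(t)+3\beta\qquad\text{for every word $t$ of }B+s\,aab\,A^2B .
\end{equation}
Put $L=B+s\,aab\,A^2B+u$. Neither $u$ nor $L$ will depend on $n$.

For $n\ge1$ let
\[
 H=\sum_{i=0}^{n-1}a^iba^{n-1-i}\,bba,\qquad G=xHu .
\]
The set $G$ consists of $n$ words with a common length and a common cost
$\gamma$. Choose $p=ab^N$, with $N\ge1$, such that $c(p)>\gamma$. Put
\[
 F'=aab\,A^2B+a^m+bsp+pG,\qquad S'=B+sF'=L+sbsp+spG .
\]
Let $\mu$ be the largest cost of a word of $S'$, so that $\mu>\gamma$. Choose
$h=a^3b^{N'}$, with $N'\ge1$, such that $c(h)>2\mu$. Finally put
\[
 F=F'+hsbsp\,G,\qquad S=B+sF=S'+s\,hsbsp\,G,
\]
\[
 \varphi=c(hsbsp)+\gamma,\qquad \tau=c(s)+\varphi .
\]
The $n$ words of $S-S'$ have cost $\tau$, and the words of $S'$ have smaller
cost.

Let
\[
 V=aab\,A^2\ \cup\ \{a^m\}\ \cup\ \{bsp\}\ \cup\ pG .
\]
The words in the four parts begin with $aab$, $aaaa$, $b$ and $ab$,
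respectively, and the words within each part have equal length. So $V$ is a
prefix code. It remains one if we add words of a common length that begin with
$h$, because $h$ begins with $aaab$. We have $VS\ge F'$, and every word of $V$
costs less than $\mu$.

\begin{lemma}\label{lem:avoid}
For every $\delta$ with $0<\delta<3\beta$ there is an admissible polynomial
$Q_\delta$ such that $[Q_\delta S]_{\varphi-\delta}=O(1)$.
\end{lemma}

\begin{proof}
Put $\lambda=\varphi-\delta$. Since $c(sb)>3\beta>\delta$, we have
\begin{equation}\label{eq:lambda}
 2\mu<c(h)+c(sp)+\gamma<\lambda<\tau .
\end{equation}
So the words of $S-S'$ never contribute at cost $\lambda$, and
$[\Pre(V)S]_\lambda=0$.

\smallskip
\emph{Case 1: $\delta\notin\{\beta,2\beta\}$.}
Take $Q_\delta=\Pre(V\cup\{hsb\})$. By \eqref{eq:tree},
\[
 T(Q_\delta)\ge VS+hsb\,S\ge F'+hsb\cdot spG=F,
\]
so $Q_\delta$ is admissible. It remains to bound $[\Pre(hsb)S']_\lambda$.
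By \eqref{eq:path}, the part $L+sbsp$ of $S'$ contributes at most $|L|+1$.
The part $spG$ can contribute only if $hsb$ has a suffix of cost $\delta$.
This word ends in $bbb$, so its nonempty suffixes of cost less than $3\beta$
have costs $\beta$ and $2\beta$. Thus $spG$ contributes nothing.

\smallskip
\emph{Case 2: $\delta\in\{\beta,2\beta\}$.}
Put
\[
 \widehat Q=\Pre(V\cup hsbsp\,G),\qquad
 \widehat P=R+(1+ba)s\widehat Q+x\Pre(H).
\]
By \eqref{eq:tree}, $\widehat Q$ is admissible. Lemma~\ref{lem:base},
\eqref{eq:sub1} and \eqref{eq:tree} give
$\Gamma(\widehat P)\ge x\,T(\Pre(H))\ge xHS\ge G$. Take
\[
 Q_\delta=\Pre(V\cup\{h\})+hsbsp\,\widehat P .
\]
Since $sbsp$ is a word of $S$, we have $T(\Pre(V\cup\{h\}))\ge F'+h\cdot sbsp$.
Hence, by \eqref{eq:sub2},
\[
 T(Q_\delta)\ge F'+hsbsp\,\Gamma(\widehat P)\ge F,
\]
so $Q_\delta$ is admissible.

At cost $\lambda$, the polynomial $\Pre(h)(L+sbsp)$ contributes at most $|L|+1$
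by \eqref{eq:path}, and $\Pre(h)\,spG$ contributes nothing by
\eqref{eq:lambda}. The remaining contribution is
$[\widehat PS]_{\gamma-\delta}$. Every word of $S-L$ has $p$ as a factor and so
costs more than $\gamma$. Hence this contribution equals
$[\widehat PL]_{\gamma-\delta}$. We treat the three terms of $\widehat P$ in
turn.
\begin{itemize}
\item The term $R$ contributes at most $5|L|$.

\item Both $p$ and $h$ cost more than $\gamma$. So every word of $\widehat Q$
of cost less than $\gamma$ lies in the fixed set $\Pre(aab\,A^2)$ or is a proper
prefix of one of the four words $a^m$, $bsp$, $p$, $h$. By \eqref{eq:path}, the
term $(1+ba)s\widehat Q$ contributes $O(1)$.

\item A word of $x\Pre(H)L$ has the form $xqt$, where $t$ is a word of $L$ and
$qv\in H$ for some nonempty word $v$. Its cost is $\gamma-\delta$ exactly when
\[
 c(v)+c(u)-c(t)=\delta .
\]
By \eqref{eq:u} this forces $t=u$, and then $c(v)=\delta$. But $v$ is a nonempty
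suffix of a word ending in $bba$. Its cost is therefore $\alpha$, or
$\alpha+\beta$, or at least $\alpha+2\beta$. Since $0<\alpha<\beta$, it is
neither $\beta$ nor $2\beta$. So the term $x\Pre(H)$ contributes nothing.
\qedhere
\end{itemize}
\end{proof}

\subsection*{Failure of (ii)}

For $y\in A$ put $\delta_y=c(y)$ and $\delta'_y=c(y)+\alpha+\beta$. Both lie in
$(0,3\beta)$. Define
\[
 P_y=R+sQ_{\delta_y}+ba\,sQ_{\delta'_y},\qquad D=\sum_{y\in A}y(P_y-1)-1 .
\]
By Lemma~\ref{lem:base}, $\Gamma(P_y)\ge AsF+xS$. Moreover,
\[
 [DS]_\tau=-[S]_\tau+\sum_{y\in A}\Bigl([(R-1)S]_{\tau-c(y)}
 +[Q_{\delta_y}S]_{\varphi-\delta_y}+[Q_{\delta'_y}S]_{\varphi-\delta'_y}\Bigr).
\]
The words of $R$ cost at most $2\alpha+3\beta<c(u)\le\mu$. So every word of
$(R-1)S$ costs either less than $2\mu$ or more than $\tau$. Since
$2\mu<\tau-c(y)<\tau$, the first term in the parentheses is zero.
Lemma~\ref{lem:avoid} now gives
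\begin{equation}\label{eq:DS}
 [DS]_\tau=-n+O(1).
\end{equation}

Choose $k\ge1$ such that $k\alpha$ exceeds the cost of every word of $P_a$.
Put
\[
 P^\circ=P_a+x\Pre(a^k),\qquad w=x\,a^k\,s\,aab,\qquad P=P^\circ+wD .
\]
By \eqref{eq:sub1} and \eqref{eq:tree}, $\Gamma(P^\circ)\ge xa^kS\ge wA^2B$.
Lemmas~\ref{lem:exchange} and~\ref{lem:code} show that $C=\Gamma(P)$ is a finite
maximal code.

Every word of $P^\circ$ costs less than $c(w)$, and every word of $S$ costs at
most $\tau$. Hence
\[
 [PS]_{c(w)+\tau}=[DS]_\tau .
\]
By \eqref{eq:DS} this is negative when $n$ is large. Fix such an $n$.
By Lemma~\ref{lem:obstruction}, no prefix code has the same multiset of costs as
$C$. So (ii) fails.

\subsection*{Failure of (iii)}

Let $z\in(0,1)$ satisfy $\sum_{y\in A}z^{c(y)}=1$, and put $\pi(v)=z^{c(v)}$.
Since $\pi(A)=1$, the equation $C=1+P(A-1)S$ gives $\pi(C)=1$. Consider the
source whose symbols are the words $v\in C$, with probabilities $\pi(v)$.

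Let $e$ be any encoding of this source. The inequality $\ln r\le r-1$ and
McMillan's inequality give
\[
 (\ln z)\sum_{v\in C}\pi(v)\bigl(c(e(v))-c(v)\bigr)
 =\sum_{v\in C}\pi(v)\ln\frac{\pi(e(v))}{\pi(v)}
 \le\pi(e(C))-1\le0 .
\]
The first inequality is strict unless $c(e(v))=c(v)$ for all $v\in C$. Since
$\ln z<0$, the identity encoding has minimum expected cost, and every encoding
that attains this minimum has the same multiset of costs as $C$. No prefix code
has these costs. So every prefix encoding is strictly more expensive, and (iii)
fails. \qed

\section{Remarks}

\paragraph{Letters of prime order.}
De Felice \cite[Theorem~4.1]{DF13} proved that if $C-1=P(A-1)S$, where $S\ge0$
and $a^p\in C$ for a prime $p$, then $P\ge0$, under an additional hypothesis on
the support of $S$. She asked whether that hypothesis can be removed
\cite[Remark~4.1]{DF13}. She also suggested that finite maximal codes containing
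$a^p$ with $p$ prime have only positive factorizations \cite[Section~9]{DF13}.
In Theorem~\ref{thm:A} we have $S\ge0$ and $a^2,b^2\in C$, so both statements
are false.

\paragraph{The code of Theorem~\ref{thm:A} is synchronizing.}
Reutenauer \cite{Reu} proved that a finite maximal code of degree $d$ satisfies
\[
 C-1=P'\bigl(d(A-1)+(A-1)Q'(A-1)\bigr)S'
\]
for some $P',Q',S'\in\Z\langle A\rangle$. Let the letters commute, divide by
$a+b-1$, and put $a=1-b$. It follows that $d$ divides every coefficient of
$P(1-b,b)\,S(1-b,b)\in\Z[b]$. In our example $P(1-b,b)\equiv1\pmod b$ and
$S(1-b,b)\equiv2+b\pmod{b^2}$. Both polynomials are primitive, so $d=1$ by
Gauss's lemma. Thus the two conjectures fail even for codes of degree $1$, that
is, for synchronizing codes.

\paragraph{What remains open.}
We do not claim that $4003$ is the least size of a counterexample. Our results
do not decide the triangle conjecture for finite maximal codes, which concerns
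only the words in $a^*ba^*$. Nor do they decide whether Shor's code is contained
in a finite maximal code.

\end{document}
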